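\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\git}{/\!\!/}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Img}{Im}

\title[A Compactification of the Space of Stable Vector Bundles]
{A Compactification of the Space of Stable Vector Bundles on a Surface}
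\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On a K3, abelian or del Pezzo surface, and on other surfaces under an unobstructedness hypothesis, we compactify the moduli space of slope-stable vector bundles of any rank and any Chern classes by a nonsingular projective orbifold whose boundary has simple normal crossings. The compactification is reached from the Uhlenbeck space by weighted blowups of its strata, taken in order. The construction rests on a quadratic normal form for the local equations at every point of the Uhlenbeck space.
\end{abstract}

\section{Introduction}

Let $S$ be a nonsingular complex projective surface with an ample divisor $H$. Fix a rank $r\geq 1$ and a numerical class $c_1$, and let $\mathring{M}_n$ be the moduli space of $\mu$-stable vector bundles on $S$ with these invariants and with $c_2=n$. This space is in general not compact, for two reasons: a bundle can acquire singular points, and it can become reducible. We assume throughout that one of the following holds.
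\begin{itemize}
\item[(a)] The canonical bundle $K_S$ is trivial.
\item[(b)] The trace $\Ext^2(F,F)\to H^2(S,\OO_S)$ is injective for every $\mu$-polystable vector bundle $F$ with invariants $r$, $c_1$ and $c_2\leq n$.
\end{itemize}
If $K_S\cdot H<0$, then $\Ext^2(F,F)=\Hom(F,F\otimes K_S)^\vee=0$, so (b) holds for all $r$, $c_1$ and $n$. We make no assumption that $H$ is generic or that rank and degree are coprime.

Our aim is to do for $\mathring{M}_n$ what Hu, Lin and Shao \cite{HLS,Shao,HS} did for parametrized rational curves in projective spaces and Grassmannians. They stratify a Quot scheme by the length of the torsion, and show that blowing up the strata in order produces a boundary with simple normal crossings. Bundles on a surface are a natural next case, since framed bundles on the plane are the based rational curves in the Grassmannian of a loop group \cite{At}. The new difficulty is that the local equations are no longer determinantal. They include the ADHM equations, and hence the equations of commuting matrices.

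We start from the Uhlenbeck space $U_n$, in the form constructed by Tajakka \cite{Ta}. Its points are the direct sums
\begin{equation}\label{polystable}
E=\bigoplus_i F_i^{\oplus m_i}\oplus\bigoplus_j \OO_{x_j}[-1]^{\oplus k_j}
\end{equation}
with invariants $r$, $c_1$, $n$, where the $F_i$ are distinct $\mu$-stable bundles of the same slope and the $x_j$ are distinct points of $S$. Let $Z_\delta\subset U_n$ be the locus where $\sum m_i^2+\sum k_j^2-1=\delta$. Then
\[
U_n=Z_0\sqcup Z_1\sqcup\cdots\sqcup Z_N,\qquad Z_0=\mathring{M}_n,
\]
for some $N$. Put $M^N:=U_n$. For $\delta=N,\dots,1$ we define a canonical weighted blowup $M^{\delta-1}\to M^\delta$ whose center is the closure of $Z_\delta$ in $M^\delta$. Let $f:\widetilde M_n:=M^0\to U_n$ be the composite, and let $\widetilde Z_\delta\subset\widetilde M_n$ be the preimage of the exceptional divisor of $M^{\delta-1}\to M^\delta$.

\begin{thm}\label{Goal}
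All the centers are nonsingular, $f$ is an isomorphism over $\mathring{M}_n$, and the following hold.
\begin{enumerate}
\item $\widetilde M_n$ is a nonsingular proper Deligne--Mumford stack with projective coarse space, in which $\mathring{M}_n$ is dense. It is the quotient of a nonsingular quasi-projective scheme by a torus.
\item The $\widetilde Z_\delta$ are nonsingular divisors, possibly empty, which meet transversally. Their union is $\widetilde M_n\setminus\mathring{M}_n$.
\end{enumerate}
\end{thm}

When no bundle can become reducible, the boundary has a simple description. For a partition $\lambda=(k_1,\dots,k_s)$ put $|\lambda|=\sum k_j$ and $s(\lambda)=s$. Write $\lambda\succeq\lambda'$ if $\lambda'$ arises from $\lambda$ by replacing each part $k_j$ with a partition of some integer between $0$ and $k_j$. Let $\NN_k$ be the moduli space of rank $r$ bundles on $\mathbb{P}^2$ with $c_2=k$, framed along the line at infinity and taken up to translation. The group $\Gm$ acts on it by dilations.

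\begin{thm}\label{Boundary}
Suppose in addition that $r\geq 2$ is prime to $c_1\cdot H$. Then each $\widetilde Z_\delta$ is a disjoint union of divisors $\widetilde Z_\lambda$, indexed by the partitions with $\sum k_j^2=\delta$.
\begin{enumerate}
\item $\widetilde Z_\lambda$ is nonempty exactly when $\mathring{M}_{n-|\lambda|}$ is, and it is irreducible if $\mathring{M}_{n-|\lambda|}$ is.
\item Away from the other boundary divisors, $\widetilde Z_\lambda$ is an \'etale locally trivial bundle over the corresponding stratum of $U_n$, with fiber $[\NN_{k_1}\times\cdots\times\NN_{k_s}/\Gm]$.
\item Nonempty divisors $\widetilde Z_\lambda$ have a common point exactly when their partitions form a chain for $\succeq$.
\item $U_n$ is normal, $K_{U_n}$ is Cartier, and
\[
K_{\widetilde M_n}=f^*K_{U_n}+\sum_\lambda\big(2r|\lambda|-2s(\lambda)-1\big)\widetilde Z_\lambda .
\]
\end{enumerate}
\end{thm}

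The mere existence of a normal crossings compactification follows from Hironaka's theorem. As in \cite{Shao}, the content here is that blowing up the modular strata is enough, so that the boundary is known. In two respects our result is weaker than that of \cite{Shao}: we work over $\CC$, and $\widetilde M_n$ is an orbifold. The problem raised in \cite{HLS,HS} for curves of higher genus is not treated here.

The closest earlier work on bundles concerns bubble trees in rank two. Chen \cite{Ch} constructed smooth orbifold compactifications of instanton moduli spaces in differential geometry, and Markushevich, Tikhomirov and Trautmann \cite{MTT} constructed an algebraic space of bundles on bubble trees. Our blowups are a form of Kirwan's reduction of stabilizers \cite{Ki,ER}, which O'Grady \cite{OG} used to resolve certain moduli spaces of rank two sheaves on K3 surfaces. We present them by torus actions, following W{\l}odarczyk \cite{Wl}. The principle that a conical stratification is resolved by blowing up its strata is due to MacPherson and Procesi \cite{MP}, and the pattern of the boundary is like that of Ulyanov's polydiagonal compactification \cite{Ul}. Under assumption (a), the quadratic form of the local equations is known; see \cite{BZ,BMM,Da}, and \cite{BGV} for the corresponding statement about algebras. We prove a version for quivers with relations at only some of the vertices, which covers (a) and (b) together.

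The proof is organized as follows. In $\S 3$ we present $U_n$ as the good moduli space of a stack of complexes. In $\S 4$ we show that this stack is, near each closed point, the product of an affine space and the quotient of a quadratic cone. In $\S 5$ we show that this property survives deformation to the normal cone of the deepest stratum, and that the largest stabilizers disappear once the unstable directions are removed. Both theorems follow by iterating this step. The noncommutative normal form used in $\S 4$ is proved in $\S 6$.

\section{Preliminaries}

All stacks are algebraic, of finite type over $\CC$, and have affine diagonal. A point means a $\CC$-point. We write $G_x$ for the stabilizer of a point $x$.

We use the following properties of a good moduli space $\pi:\XX\to X$ \cite{Alp,AHR}. Its formation commutes with base change on $X$. If $\mathcal{A}$ is a quasi-coherent $\OO_\XX$-algebra of finite type, then $\pi_*\mathcal{A}$ is of finite type and $\Spec\mathcal{A}\to\Spec\pi_*\mathcal{A}$ is a good moduli space. Each fiber of $\pi$ contains exactly one closed point. Its stabilizer is reductive, and all other points of the fiber have stabilizers of smaller dimension.

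A morphism $\mathcal{W}\to\XX$ is \emph{strongly \'etale} if it is the base change of an \'etale morphism $W\to X$. Such a morphism preserves closed points and stabilizers. For closed points $x\in\XX$ and $y\in\mathcal{Y}$, we write $(\XX,x)\sim(\mathcal{Y},y)$ if they have a common strongly \'etale neighborhood. This is an equivalence relation. It can be tested formally, by \cite[Theorem 4.19 and Proposition 4.13]{AHR}.

\begin{thm}[Alper--Hall--Rydh]\label{slice}
Let $x\in\XX$ and $y\in\mathcal{Y}$ be closed points of stacks with good moduli spaces. If there is an isomorphism $G_x\simeq G_y$ and an equivariant isomorphism of the formal miniversal deformation spaces of $x$ and $y$, then $(\XX,x)\sim(\mathcal{Y},y)$.
\end{thm}

Next we recall weighted blowups \cite{ATW,Wl}. Let $M$ be a Deligne--Mumford stack. Let $\OO_M=J_0\supset J_1\supset\cdots$ be ideals such that $J_aJ_b\subset J_{a+b}$ and $\bigoplus_{m\geq0}J_m$ is of finite type, and put $J_m=\OO_M$ for $m<0$. The \emph{weighted blowup} of $M$ with center $V(J_1)$ is
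\begin{equation}\label{weighted}
\Big[\Big(\Spec\bigoplus_{m\in\mathbb{Z}}J_mt^{-m}\ \setminus\ V\big(J_mt^{-m}:m>0\big)\Big)\Big/\Gm\Big],
\end{equation}
and its exceptional divisor is $\{t=0\}$. It is a Deligne--Mumford stack, proper over $M$ and isomorphic to $M$ away from the center. If $q$ is the map from $M$ to its coarse space, the coarse space of (\ref{weighted}) is $\Proj\bigoplus_{m\geq 0}q_*J_m$. It is therefore projective whenever the coarse space of $M$ is.

Lastly we recall Kuranishi's equations. Let $E_1,\dots,E_l\in D^b(S)$ satisfy
\begin{equation}\label{orthogonal}
\Ext^{<0}(E_j,E_i)=0,\qquad \Hom(E_i,E_i)=\CC,\qquad \Hom(E_j,E_i)=0\ \text{ for } i\neq j.
\end{equation}
Let $Q$ be the quiver with vertices $1,\dots,l$ whose arrows $a:j\to i$ correspond to the elements $\xi_a$ of a basis of $\Ext^1(E_j,E_i)$. We write $h(a)=i$ and $t(a)=j$, and we compose paths as we compose maps. Let $\Lambda$ be the path algebra of $Q$, completed with respect to length. For an object $E=\bigoplus E_i\otimes W_i$, with $W_i$ nonzero vector spaces, we have
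\[
\mathrm{Aut}(E)=\prod_i\GL(W_i),\qquad \Ext^1(E,E)=\Rep(Q,W):=\bigoplus_a\Hom(W_{t(a)},W_{h(a)}).
\]

Choose a finite locally free resolution $E_i^\bullet$ of each $E_i$. Let $\mathcal{A}_{ij}$ be the total Dolbeault complex of $\mathcal{H}om^\bullet(E_j^\bullet,E_i^\bullet)$, with differential $d$. Choose decompositions
\[
\mathcal{A}^q_{ij}=\Img d\oplus\mathcal{H}^q_{ij}\oplus L^q_{ij},\qquad \ker d=\Img d\oplus\mathcal{H}^q_{ij}.
\]
Let $p$ be the projection to $\mathcal{H}^q_{ij}=\Ext^q(E_j,E_i)$, and let $\eta$ be the projection to $\Img d$ followed by $d^{-1}:\Img d\to L^{q-1}_{ij}$. For paths of positive length define elements of degree one by
\[
\alpha_a=\xi_a,\qquad \alpha_w=-\sum_{w=uv}\eta(\alpha_u\alpha_v)\quad\text{if $w$ has length at least $2$},
\]
and put
\begin{equation}\label{rho}
\rho=\sum_{u,v}p(\alpha_u\alpha_v)\otimes uv .
\end{equation}
Both sums run over composable paths $u,v$ of positive length. Substituting matrices for the arrows turns $\rho$ into a formal map $\Ext^1(E,E)\to\Ext^2(E,E)$. Its quadratic term is the Yoneda square.

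\begin{prop}[Kuranishi]\label{Kuranishi}
The zero scheme of $\rho$ in the formal completion of $\Rep(Q,W)$ at $0$ is the formal miniversal deformation space of $E$, with its action of $\mathrm{Aut}(E)$. The obstruction to extending a deformation across a small extension is the value of $\rho$ on a lift of it to $\Rep(Q,W)$.
\end{prop}

This is the Kuranishi construction \cite{GM} for the differential graded Lie algebra $\bigoplus\mathcal{A}_{ij}\otimes\Hom(W_j,W_i)$, which governs the deformations of $E$ \cite{ELO}. It is equivariant because the decompositions were chosen independently of the $W_i$.

\section{The Uhlenbeck compactification and its boundary}

Let $\mathfrak{M}_n$ be the stack of complexes $E\in D^b(S)$ with invariants $r$, $c_1$, $n$ such that $\mathcal{H}^0(E)$ is a $\mu$-semistable torsion-free sheaf, $\mathcal{H}^1(E)$ has finite length, and the other cohomology sheaves vanish. Up to a shift, these are the semistable objects for a Bridgeland stability condition. The next theorem is proved in \cite{Ta}, where the existence of the good moduli space comes from \cite{AHH}.

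\begin{thm}[Tajakka]\label{Tajakka}
The stack $\mathfrak{M}_n$ is of finite type and is open in the stack of complexes without negative self-extensions. It has a projective good moduli space $U_n$. Its closed points are the objects {\rm(\ref{polystable})}.
\end{thm}

Let $\XX_n$ be the rigidification of $\mathfrak{M}_n$ by the scalar automorphisms. It has the same good moduli space and the same miniversal deformation spaces. The stabilizer of (\ref{polystable}) in $\XX_n$ is the connected group
\[
\Big(\prod_i\GL_{m_i}\times\prod_j\GL_{k_j}\Big)\Big/\Gm .
\]
Thus $Z_\delta$ is the image of the closed points whose stabilizer has dimension $\delta$. The union of the $Z_e$ with $e\geq\delta$ is the image of a closed substack, so it is closed. Since $r>0$, the stabilizer is trivial only when $E$ is a $\mu$-stable bundle. Hence $Z_0=\mathring{M}_n$.

For $x\in S$ put $P_x=\OO_x[-1]$. We record the extensions between the summands of (\ref{polystable}).

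\begin{lemma}\label{ExtTable}
Let $F$ be a vector bundle and let $x\neq y$ be points of $S$.
\begin{enumerate}
\item $\Ext^*(P_x,P_x)=\bigwedge^*T_xS$ as algebras, and $\Ext^*(P_x,P_y)=0$.
\item $\Ext^q(F,P_x)=\Ext^q(P_x,F)=0$ for $q\neq 1$.
\item The Yoneda product $\Ext^1(F,P_x)\times\Ext^1(P_x,F)\to\Ext^2(P_x,P_x)\simeq\CC$ is a perfect pairing of spaces whose dimension is the rank of $F$.
\end{enumerate}
In particular, the distinct summands of {\rm(\ref{polystable})} satisfy {\rm(\ref{orthogonal})}.
\end{lemma}
\begin{proof}
Part (1) follows from the Koszul resolution of $\OO_x$. We have $\Ext^q(F,P_x)=H^{q-1}(F^\vee\otimes\OO_x)$, which is the fiber $F^\vee|_x$ for $q=1$ and is zero otherwise. The rest of (2) and (3) is Serre duality, because $P_x\otimes K_S\simeq P_x$. For the last assertion it remains to note that a nonzero map between $\mu$-stable bundles of the same slope is an isomorphism.
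\end{proof}

\section{More about the boundary}

The following property drives the induction. The functions $t_j$ in it will be the equations of the exceptional divisors.

\begin{defn}\label{conical}
A \emph{cone model} is a stack $A\times[C/G]$, where $A$ is an affine space with coordinates, $G$ is a connected reductive group, and $C$ is a nonempty closed subscheme of a representation $V$ with $V^G=0$, stable under $G$ and under scalars. A stack $\XX$ with a good moduli space and a finite list of regular functions $t_j$ is \emph{conical} if every closed point $x$ has a \emph{chart}, that is, an equivalence
\[
(\XX,x)\sim(A\times[C/G],0)
\]
with a cone model, under which those $t_j$ that vanish at $x$ become distinct coordinates of $A$.
\end{defn}

In a cone model, the points whose stabilizer has dimension $\dim G$ are those of $A\times\{0\}$, because $G$ is connected and $V^G=0$. So $[C/G]$ is the fiber at $x$ of the normal cone to the reduced locus where the stabilizer has dimension $\dim G_x$. It does not depend on the chart, and we call it the \emph{cone at $x$}.

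\begin{lemma}\label{nearby}
Let $\XX$ be conical, choose a chart at $x$, and let $c$ be a closed point of $[C/G]$. There is a closed point $y\in\XX$, at which the same $t_j$ vanish as at $x$, and an equivalence
\[
(A\times[C/G],(0,c))\sim(\XX,y)
\]
which matches these $t_j$ with the corresponding coordinates of $A$.
\end{lemma}
\begin{proof}
Let $\mathcal{W}$ be the common neighborhood in the chart, shrunk so that the other $t_j$ are invertible on it. The image of $\mathcal{W}$ in $A\times C\git G$ is an open neighborhood of the origin, so it contains the image of $(0,\epsilon c)$ for some $\epsilon\neq0$. Lift $(0,\epsilon c)$ to a closed point of $\mathcal{W}$, and let $y$ be its image in $\XX$. Multiplication by $\epsilon$ on $C$ is an automorphism of the model which fixes the coordinates of $A$ and carries $(0,c)$ to $(0,\epsilon c)$.
\end{proof}

To show that $\XX_n$ is conical we must remove the higher order terms from (\ref{rho}). Let $Q$ be any finite quiver and let $R$ be a set of vertices. Suppose that the arrows with at least one end in $R$ are grouped into pairs $\{a,a^*\}$ of distinct arrows with $h(a^*)=t(a)$ and $t(a^*)=h(a)$, and that signs $\e(a)=-\e(a^*)=\pm1$ are given. Put
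\[
\mu=\sum_{h(a)\in R}\e(a)\,aa^*\in\Lambda .
\]
Let $\Lambda_R$ be the quotient of $\Lambda$ by the closed ideal generated by the vertices outside $R$. Call an element of $\Lambda$ \emph{balanced} if its image in $\Lambda_R$ lies in the closure of the linear span of the commutators.

\begin{prop}\label{NormalForm}
Let $\sigma\in\Lambda$ be balanced, and suppose that $\sigma-\mu$ is a formal linear combination of closed paths of length at least $3$ based at vertices of $R$. Then some continuous automorphism of $\Lambda$, which fixes the vertices and is the identity modulo paths of length at least $2$, carries $\sigma$ to $\mu$.
\end{prop}

The proof involves no geometry, and we postpone it to $\S 6$.

\begin{thm}\label{LocalModel}
The stack $\XX_n$, with the empty list of functions, is conical. At a closed point $E=\bigoplus E_i\otimes W_i$ a model is $[\mu^{-1}(0)/G]$, where $\mu^{-1}(0)\subset\Rep(Q,W)$ and $G=\prod\GL(W_i)/\Gm$. Here $R$ consists of all vertices in case {\rm(a)}, and of the vertices $P_{x_j}$ in case {\rm(b)}.
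\end{thm}
\begin{proof}
We first show that, for suitable bases $\xi_a$, the miniversal deformation space of $E$ is cut out by an element $\sigma$ as in Proposition \ref{NormalForm}.

\emph{Case} (a). Let $\omega$ be a nowhere vanishing holomorphic $2$-form. On $\mathcal{A}^2_{ii}$ put $\tau(\alpha)=\int_S\omega\wedge\str(\alpha)$, where $\str$ is the supertrace. This functional vanishes on $\Img d$, and $\tau(\alpha\beta)=-\tau(\beta\alpha)$ for $\alpha\in\mathcal{A}^1_{ij}$ and $\beta\in\mathcal{A}^1_{ji}$. By Serre duality, $\Ext^2(E_j,E_i)=0$ for $i\neq j$, the functional $\tau$ identifies $\Ext^2(E_i,E_i)$ with $\CC$, and $\tau(\xi\xi')$ is a symplectic form on $\bigoplus\Ext^1(E_j,E_i)$. Take the $\xi_a$ to be a symplectic basis.

Since $\tau$ is nonzero on $\mathcal{H}^2_{ii}$, we may choose $L^2_{ii}$ inside $\ker\tau$. Then $\tau\circ p=\tau$, and (\ref{rho}) becomes
\[
\sigma=\sum_{u,v}\tau(\alpha_u\alpha_v)\,uv=\frac12\sum_{u,v}\tau(\alpha_u\alpha_v)\,(uv-vu),
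\]
summed over the pairs for which $uv$ is closed. This element is balanced, and its quadratic term is $\mu$.

\emph{Case} (b). Let $F$ be the locally free part of $E$. By Lemma \ref{ExtTable}, $\rho$ has a component $\rho_F$ with values in $\Ext^2(F,F)$, one component $\rho_j\in\Lambda$ for each vertex $P_{x_j}$, and no others. The same lemma provides bases in which
\[
\rho_j=b_1b_2-b_2b_1+\sum_a aa^*+(\text{longer closed paths at }P_{x_j}).
\]
Here $b_1,b_2$ are the two loops at $P_{x_j}$, and $a$ runs over the arrows from the vertices $F_i$ to $P_{x_j}$. So the quadratic term of $\sum\rho_j$ is $\mu$.

We claim that the equations $\rho_F=0$ are redundant. Let $(\widehat\OO,\mathfrak{m})$ be the completed local ring of $\Rep(Q,W)$ at $0$. Let $\mathfrak{a}\subset\mathfrak{b}$ be the ideals generated by the matrix entries of the $\rho_j$ and of $\rho$, respectively. For each $l$ consider the small extension
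\[
\widehat\OO/(\mathfrak{a}+\mathfrak{m}\mathfrak{b}+\mathfrak{m}^l)\longrightarrow\widehat\OO/(\mathfrak{b}+\mathfrak{m}^l).
\]
The obstruction to extending the miniversal family across it is the class of $\rho_F$. The supertrace is a morphism of differential graded Lie algebras to the Dolbeault complex of $\OO_S$. That complex is abelian, so every obstruction has trace zero. By (b), the class of $\rho_F$ vanishes. Hence $\mathfrak{b}\subset\mathfrak{a}+\mathfrak{m}\mathfrak{b}+\mathfrak{m}^l$ for all $l$. Krull's intersection theorem and Nakayama's lemma give $\mathfrak{b}=\mathfrak{a}$.

It remains to make the $\rho_j$ balanced. The algebra $\Lambda_R$ is a product of copies of $\CC\langle\!\langle b_1,b_2\rangle\!\rangle$, one for each $j$. The image $\bar\rho_j$ of $\rho_j$ is computed entirely inside the Dolbeault algebra of $P_{x_j}$, so it is the relation (\ref{rho}) for that object alone. Deformations of $\OO_{x_j}$ are unobstructed, so $\bar\rho_j$ maps to zero in the commutative ring $\CC[[b_1,b_2]]$. Thus $\bar\rho_j$ lies in the closed ideal generated by $[b_1,b_2]$, and its leading term is $[b_1,b_2]$. By induction on length we can therefore write
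\[
[b_1,b_2]=\bar\rho_j+\sum_{u,v}c_{u,v}\,u\bar\rho_jv,\qquad c_{u,v}\in\CC,
\]
where $u,v$ are words in $b_1,b_2$, not both empty. Put $\sigma_j=\rho_j+\sum c_{u,v}\,u\rho_jv$ and $\sigma=\sum\sigma_j$. Then $\sigma$ is balanced and has quadratic term $\mu$. By Nakayama's lemma its matrix entries generate $\mathfrak{a}$.

\emph{Conclusion in both cases.} The automorphism given by Proposition \ref{NormalForm} induces a $G$-equivariant automorphism of the formal completion of $\Rep(Q,W)$, which identifies the zero schemes of $\sigma$ and $\mu$. Since $\mu$ is quadratic, the completion of $\mu^{-1}(0)$ is the miniversal deformation space of $0\in[\mu^{-1}(0)/G]$. Theorem \ref{slice} now gives $(\XX_n,E)\sim([\mu^{-1}(0)/G],0)$.

Write $\Rep(Q,W)=A\oplus V$. Here $A$ consists of the representations in which the loops are scalars and the other arrows vanish, and $V$ consists of those in which the loops are traceless. The group $G$ acts trivially on $A$, and $V^G=0$. Loops at vertices of $R$ enter $\mu$ only through commutators, and the other loops do not enter at all. Hence $\mu^{-1}(0)=A\times C$, where $C=\mu^{-1}(0)\cap V$ is a cone.
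\end{proof}

\begin{cor}
Each stratum $Z_\delta$ is nonsingular, and the isomorphism class of the stabilizer is locally constant along it.
\end{cor}

We make the cones explicit when $r\geq2$ is prime to $c_1\cdot H$. In this case the locally free part $F$ of (\ref{polystable}) is $\mu$-stable, and $F\in\mathring{M}_{n-|\lambda|}$, where $\lambda=(k_1,\dots,k_s)$. The stabilizer is $G_\lambda=\prod\GL_{k_j}$, and it determines $\lambda$. So $Z_\delta$ is a disjoint union of open and closed subsets $Z_\lambda$. Each $Z_\lambda$ is the image of the product of $\mathring{M}_{n-|\lambda|}$ with the space of $s$ distinct points of $S$. The cone at a point of $Z_\lambda$ is $[\prod C_{k_j}/G_\lambda]$, where
\begin{equation}\label{ADHM}
C_k=\big\{(B_1,B_2,I,J)\ \big|\ \tr B_1=\tr B_2=0,\ \ [B_1,B_2]+IJ=0\big\}.
\end{equation}
The matrices $B_1,B_2$ are $k\times k$, while $I$ is $k\times r$ and $J$ is $r\times k$.

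These are the ADHM equations. We use the following facts about them; see \cite[Chapter 3]{DK}, \cite[Chapters 2 and 3]{Na} and \cite{CB01,CB03}.

\begin{prop}\label{ADHMfacts}
Let $r\geq 2$ and $k\geq 1$.
\begin{enumerate}
\item The closed $\GL_k$-orbits in $C_k$ correspond to pairs, taken up to simultaneous translation, of a framed bundle on $\mathbb{P}^2$ with $c_2=k'\leq k$ and an effective zero-cycle of degree $k-k'$ on $\CC^2$. Every $k'$ with $0\leq k'\leq k$ occurs. If the cycle has multiplicities $l_i$, the stabilizer is $\prod\GL_{l_i}$.
\item $C_k\git\GL_k$ is a normal irreducible variety of dimension $2rk-2$. The locus $k'=k$ is $\NN_k$. It is open and nonsingular, and its complement has codimension at least $2$.
\item The form $\tr(dB_1\wedge dB_2+dI\wedge dJ)$ descends to a symplectic form on $\NN_k$.
\end{enumerate}
\end{prop}

\section{Successive blowups and main theorems}

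We begin with a single step. Let $\XX$ be a conical stack with functions $t_j$ and good moduli space $\pi:\XX\to X$. Suppose that all stabilizers have dimension at most $\delta$, where $\delta>0$. Let $\mathcal{Z}\subset\XX$ be the reduced closed substack where the dimension equals $\delta$. It may be empty, and all its points are closed. Let $\mathcal{I}$ be its ideal, with $\mathcal{I}^m=\OO_\XX$ for $m\leq0$. Put
\[
J_m=\pi_*\mathcal{I}^m,\qquad Z=V(J_1)=\pi(\mathcal{Z}).
\]
The morphism
\[
\Spec\bigoplus_{m\in\mathbb{Z}}\mathcal{I}^mt^{-m}\longrightarrow\Spec\bigoplus_{m\in\mathbb{Z}}J_mt^{-m}
\]
is a good moduli space. Let $X'$ be the complement of $V(J_mt^{-m}:m>0)$ in the target, and let $\XX'$ be its preimage in the source. Then $\XX'\to X'$ is a good moduli space, and $t$ is a regular function on $\XX'$. The construction commutes with strongly \'etale base change.

\begin{prop}\label{Step}
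\begin{enumerate}
\item $Z$ is nonsingular, and the locus where no $t_j$ vanishes is dense in it.
\item The preimage of $X\setminus Z$ in $X'$ is $\{t\neq0\}$, and it equals $(X\setminus Z)\times\Gm$.
\item For $x\in\mathcal{Z}$, the points of $X'$ over $\pi(x)$ correspond to the closed points other than the vertex in the cone at $x$. Corresponding closed points have the same stabilizer.
\item $\XX'$ is conical with respect to the functions $t_j$ and $t$, and its stabilizers have dimension less than $\delta$. Every cone of $\XX'$ is isomorphic to a cone of $\XX$.
\end{enumerate}
\end{prop}
\begin{proof}
Over $X\setminus Z$ the ideal $\mathcal{I}$ is the unit ideal, so there $\XX'=\XX\times\Gm$ and all assertions are clear. It remains to work over a point $\pi(x)$ with $x\in\mathcal{Z}$. Choose a chart $A\times[C/G]$ at $x$, so that $\dim G=\delta$. In this chart $\mathcal{Z}=A\times[\{0\}/G]$ and $Z=A$. The $t_j$ which vanish at $x$ are coordinates of $A$. This proves (1).

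For $m\geq0$, the ideal $\mathcal{I}^m$ consists of the functions of degree at least $m$ along $C$. Sending $gt^{-e}$ to $g$, for $g$ homogeneous of degree $e$, gives an equivariant isomorphism
\[
\bigoplus_{m\in\mathbb{Z}}\mathcal{I}^mt^{-m}\simeq\CC[A\times C][t].
\]
The ideal generated by the $J_mt^{-m}$ with $m>0$ becomes the ideal generated by the $G$-invariants of positive degree on $C$. Let $C^{ss}\subset C$ be the open set where these invariants do not all vanish. Then in the chart the morphism $\XX'\to\XX$ is
\begin{equation}\label{chart}
A\times[C^{ss}/G]\times\AAA^1\longrightarrow A\times[C/G],\qquad (a,c,t)\longmapsto(a,tc).
\end{equation}
A point $(a,c,t)$ lies over $\pi(x)$ exactly when $a=0$ and $tc\notin C^{ss}$. Since $c\in C^{ss}$, the second condition means $t=0$. The closed orbits of $C^{ss}$ are the nonzero closed orbits of $C$. This proves (2) and (3).

Let $x'=(0,c,0)$ be a closed point over $\pi(x)$. Because $V^G=0$ and $G$ is connected, $\dim G_c<\delta$. So all closed points of $\XX'$, and hence all its points, have stabilizers of dimension less than $\delta$. With $y$ as in Lemma \ref{nearby}, we have
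\[
(\XX',x')\sim\big(A\times[C/G]\times\AAA^1,(0,c,0)\big)\sim\big(\XX\times\AAA^1,(y,0)\big).
\]
These equivalences respect $t$ and the $t_j$ that vanish at $x'$. The product of a chart at $y$ with $\AAA^1$ is therefore a chart at $x'$. This proves (4).
\end{proof}

We now iterate. Let $\XX$ be conical with the empty list of functions, with good moduli space $U$ and with stabilizers of dimension at most $N$. As before, $Z_\delta\subset U$ is the image of the closed points whose stabilizer has dimension $\delta$. Put
\[
\XX^N=\XX,\qquad \XX^{\delta-1}=(\XX^\delta)'\quad\text{for }\delta=N,\dots,1,
\]
and write $t_\delta$ for the function introduced at step $\delta$. Let $X^\delta$ be the good moduli space of $\XX^\delta$.

The torus $T^\delta=\Gm^{N-\delta}$ acts on $\XX^\delta$ over $\XX$. Indeed, an action on $\XX^\delta$ preserves $\mathcal{Z}$, so it lifts to $\XX^{\delta-1}$, and it commutes there with the $\Gm$ coming from the grading. Define
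\[
M^\delta=[X^\delta/T^\delta].
\]
The ideals $J_m$ descend to $M^\delta$, and $M^{\delta-1}$ is their weighted blowup (\ref{weighted}).

\begin{thm}\label{MainTheorem}
Suppose that $U$ is projective.
\begin{enumerate}
\item Each $M^\delta$ is a proper Deligne--Mumford stack with projective coarse space. The morphism $M^\delta\to U$ is an isomorphism over $Z_0\cup\cdots\cup Z_\delta$, and the preimage of this open set is $\{t_N\cdots t_{\delta+1}\neq0\}$.
\item The center of $M^{\delta-1}\to M^\delta$ is nonsingular and is the closure of $Z_\delta$.
\item $X^0$ is a nonsingular quasi-projective scheme. The divisors $\{t_\delta=0\}$ in $M^0$ are nonsingular and meet transversally.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) follows by descending induction on $\delta$ from the properties of weighted blowups and Proposition \ref{Step}(2). The same induction shows that over $Z_0\cup\cdots\cup Z_\delta$ we have $\XX^\delta=\XX\times T^\delta$. So the center meets this open set in $Z_\delta$, and (2) follows from Proposition \ref{Step}(1).

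By Proposition \ref{Step}(4), the stack $\XX^0$ is conical with respect to $t_1,\dots,t_N$, and its stabilizers have dimension zero. In any chart, $G$ is then connected and finite, hence trivial. Therefore $V=V^G=0$, and the model is the affine space $A$. It follows that $\XX^0=X^0$ is nonsingular, and that the $t_\delta$ vanishing at any point form part of a system of local coordinates. The scheme $X^0$ is quasi-affine and of finite type over $U$, so it is quasi-projective. Finally, $X^0\to M^0$ is smooth and surjective, so nonsingularity and transversality pass to $M^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Goal}]
By Theorems \ref{Tajakka} and \ref{LocalModel}, we may apply Theorem \ref{MainTheorem} to $\XX_n$. We have $\widetilde M_n=[X^0/T^0]$ and $\widetilde Z_\delta=\{t_\delta=0\}$. The complement of these divisors is $Z_0=\mathring{M}_n$, which is therefore dense.
\end{proof}

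The space $U_n$ may be nonreduced, or may have components that contain no stable bundle. The theorem shows that such features disappear in the course of the blowups.

The construction also describes the points of the compactification, in the spirit of the complete quotients of \cite{HS}.

\begin{prop}\label{Points}
A point of $\widetilde M_n$ is a sequence $(x_0,x_1,\dots,x_l)$ of the following kind, taken up to the action of $\Gm^l$ which rescales the cones.
\begin{enumerate}
\item $x_0$ is an object {\rm(\ref{polystable})}.
\item For $i<l$, the point $x_{i+1}$ is a closed point other than the vertex in the cone at $x_i$.
\item The stabilizer of $x_l$ is trivial.
\end{enumerate}
The point lies on $\widetilde Z_\delta$ exactly when $\delta=\dim G_{x_i}$ for some $i<l$.
\end{prop}
\begin{proof}
Follow a closed point up the tower $\XX^\delta$. Suppose we have reached $x_i$. At a step with $\delta>\dim G_{x_i}$, a lift is a choice of $t_\delta\neq0$, by Proposition \ref{Step}(2). The new factor $\Gm$ normalizes it to $1$ in a unique way. At the step $\delta=\dim G_{x_i}$ we have $t_\delta=0$, and by Proposition \ref{Step}(3) a lift is a choice of $x_{i+1}$. We regard it as a closed point of $\XX^{\delta-1}$, where its own cone is defined, and the new factor $\Gm$ rescales it.
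\end{proof}

Under the hypotheses of Theorem \ref{Boundary}, such a sequence is a bubble tree with levels. The object $x_0$ is a stable bundle with a zero-cycle on $S$. By Proposition \ref{ADHMfacts}, $x_1$ replaces each point of this cycle by a framed bundle on a plane together with a zero-cycle on that plane. The later terms repeat this operation until no points are left.

\begin{proof}[Proof of Theorem \ref{Boundary}]
By Proposition \ref{Step}(4), every cone of every $\XX^\delta$ is isomorphic to $[\prod C_{k_j}/G_\lambda]$ for a partition $\lambda$, which the stabilizer determines. Call $\lambda$ the type of the point. It is locally constant along each center. Let $\widetilde Z_\lambda$ be the part of $\widetilde Z_\delta$ lying over the points of type $\lambda$ in the center. In the notation of Proposition \ref{Points}, it consists of the sequences in which some $x_i$ has type $\lambda$.

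We begin with (2). Consider the locus in $\widetilde M_n$ where $t_e\neq0$ for all $e\neq\delta$. By (\ref{chart}) and Proposition \ref{ADHMfacts}, over a chart at a point of $Z_\lambda$ this locus and its map to $U_n$ are pulled back from
\begin{equation}\label{openpart}
\big[A\times\NN\times\AAA^1/\Gm\big]\longrightarrow A\times\prod_jC_{k_j}\git\GL_{k_j},\qquad(a,c,t)\longmapsto(a,tc),
\end{equation}
where $\NN=\prod\NN_{k_j}$. Setting $t=0$ proves (2).

The fiber $[\NN/\Gm]$ is nonempty and irreducible. The bundle in (2) is dense in $\widetilde Z_\lambda$, because the boundary has simple normal crossings. Part (1) now follows from the description of $Z_\lambda$ in $\S 4$.

By Proposition \ref{ADHMfacts}(1), the types of the nonzero closed points in a cone of type $\lambda$ are exactly the partitions $\lambda'\neq\lambda$ with $\lambda\succeq\lambda'$. The empty partition is among them. The relation $\succeq$ is transitive, so (3) follows from Proposition \ref{Points}.

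It remains to prove (4). By Proposition \ref{ADHMfacts}(2), the space $U_n$ is normal and the complement of $\mathring{M}_n$ has codimension at least $2$. Let $\Omega$ be the top exterior power of the symplectic form on $\NN$, and let $da$ be a volume form on $A$. Then $da\wedge\Omega$ generates the canonical sheaf in the chart, so $K_{U_n}$ is Cartier. The symplectic form has weight $2$ under scaling, so $\Omega$ has weight
\[
w=\dim\NN=2r|\lambda|-2s(\lambda).
\]
Scaling acts on $\NN$ with finite stabilizers. Through any point of $\NN$ we can therefore choose a locally closed hypersurface $\Sigma$ transverse to the generating vector field $v$. Then $A\times\Sigma\times\AAA^1$ is \'etale over the source of (\ref{openpart}), and $da\wedge\Omega$ pulls back to
\[
\pm\,t^{w-1}\,dt\wedge da\wedge(\iota_v\Omega)|_\Sigma .
\]
The form $(\iota_v\Omega)|_\Sigma$ vanishes nowhere, so the order along $\widetilde Z_\lambda$ is $w-1$.
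\end{proof}

Case (a) of the proof of Theorem \ref{LocalModel} used only (\ref{orthogonal}). That condition also holds for the stable summands of a Gieseker polystable sheaf. So Theorem \ref{MainTheorem} applies to the rigidified stack of Gieseker semistable sheaves, and we obtain an orbifold version of O'Grady's resolution \cite{OG} for all Chern characters.

\begin{cor}
Let $S$ be a K3 or abelian surface with any polarization, and let $U$ be a moduli space of Gieseker semistable sheaves on $S$. The blowups of Theorem \ref{MainTheorem} turn $U$ into a nonsingular projective orbifold in which the complement of the stable locus is a divisor with simple normal crossings.
\end{cor}

\begin{rem}
The stabilizers of $\widetilde M_n$ are finite subgroups of a torus. Bergh's destackification \cite{Be} therefore applies. By further blowups and root constructions over the boundary, it replaces $\widetilde M_n$ with a nonsingular projective scheme whose boundary still has simple normal crossings. We have no modular description of that scheme.
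\end{rem}

\section{The normal form of the relations}

In this section we prove Proposition \ref{NormalForm}. For $d\geq3$ let $\Theta_d$ be the space of continuous derivations $\theta$ of $\Lambda$ which kill the vertices and send each arrow to a linear combination of paths of length $d-1$ with the same ends. Put
\[
D_d=\{\theta(\mu)\ |\ \theta\in\Theta_d\}.
\]
This is a linear space of combinations of closed paths of length $d$ based in $R$.

\begin{lemma}\label{tangent}
Every balanced linear combination of closed paths of length $d$ based in $R$ lies in $D_d$.
\end{lemma}
\begin{proof}
Let $aw$ be a closed path of length $d$, where $a$ is an arrow with $h(a)\in R$. The path $w$ has the same ends as $a^*$. Let $\theta$ send $a^*$ to $\e(a)w$ and all other arrows to zero. The arrow $a^*$ occurs in $\mu$ in the term $\e(a)aa^*$. It also occurs in the term $-\e(a)a^*a$ if $t(a)\in R$, and nowhere else. Hence
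\begin{equation}\label{moves}
aw-wa\in D_d\ \text{ if } t(a)\in R,\qquad\quad aw\in D_d\ \text{ if } t(a)\notin R.
\end{equation}

Consider first a closed path $a_1\cdots a_d$ based in $R$ which visits a vertex outside $R$. Let $i$ be the least index with $t(a_i)\notin R$. The first rule in (\ref{moves}), used $i-1$ times, shows that the path is congruent to $a_i\cdots a_da_1\cdots a_{i-1}$ modulo $D_d$. By the second rule this rotated path lies in $D_d$.

We may therefore assume that the given combination involves only paths that stay in $R$. Modulo commutators, the closed paths of $\Lambda_R$ taken up to rotation are linearly independent. So in a balanced combination, the coefficients of the rotations of any one closed path add up to zero. Such a combination is a sum of multiples of differences $aw-wa$, and these lie in $D_d$ by (\ref{moves}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{NormalForm}]
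A continuous automorphism of $\Lambda$ that fixes the vertices preserves the kernel of $\Lambda\to\Lambda_R$ and carries commutators to commutators. It therefore preserves balanced elements. It also preserves formal combinations of closed paths based in $R$.

Suppose that, after applying such an automorphism, we have
\[
\sigma=\mu+\sigma_d+(\text{paths of length}>d),
\]
where $\sigma_d$ is homogeneous of length $d\geq3$. The closed span of the commutators is graded by length, so $\sigma_d$ is balanced. By Lemma \ref{tangent}, $\sigma_d=\theta(\mu)$ for some $\theta\in\Theta_d$. Let $\psi_d$ be the automorphism which fixes the vertices and sends each arrow $a$ to $a-\theta(a)$. Since $2(d-1)>d$, we have
\[
\psi_d(\sigma)\equiv\mu-\theta(\mu)+\sigma_d=\mu
\]
modulo paths of length greater than $d$. We may thus repeat the argument with $d+1$ in place of $d$.

The automorphism $\psi_d$ is the identity modulo paths of length at least $d-1$. Hence the composites $\psi_d\circ\cdots\circ\psi_3$ converge to a continuous automorphism of $\Lambda$. It fixes the vertices, is the identity modulo paths of length at least $2$, and carries $\sigma$ to $\mu$.
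\end{proof}

\end{document}
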